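\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=27mm]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\mathbf{E}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\bs}{\boldsymbol}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\dist}{dist}

\title[A short proof of the spectral radius asymptotics]{A short proof of the precise asymptotics\\ for the spectral radius of a random matrix}
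\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Cipolloni, Erd\H{o}s and Xu determined the spectral radius of an $n\times n$ matrix with complex i.i.d.\ entries up to an error of order $(n\log n)^{-1/2}$. We give an elementary proof of their theorem. It consists of one resolvent estimate for the Ginibre ensemble and one second order Lindeberg replacement. It needs no Hermitization, local law, singular value estimate or Dyson Brownian motion. The same argument gives the Gumbel limit, and it only requires independent entries with a bounded moment of some order $p>8/3$.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be an $n\times n$ matrix with independent, identically distributed (i.i.d.) centred entries of variance $1/n$. Its spectral radius $\rho(X)$ is the growth rate of the iterates $X^k$, and interest in it goes back to May's work on the stability of large random systems~\cite{May}. Geman~\cite{Geman} and Bai and Yin~\cite{BaiYin} showed under moment conditions that $\rho(X)$ is asymptotically at most one, while the circular law~\cite{Girko,Bai,TV10} gives the opposite inequality. The convergence $\rho(X)\to1$ in probability is now known with no further moment assumption~\cite{BCG}. When all moments are finite, the error is at most $n^{-1/2+\epsilon}$ with high probability~\cite{AEK}.

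For complex Gaussian entries, i.e.\ for the Ginibre ensemble, Rider~\cite{Rider} deduced from a theorem of Kostlan~\cite{Kostlan} that the random variable $\mathcal G_n$ defined by
\begin{equation}\label{Gn}
\rho(X)=1+\sqrt{\frac{\gamma_n}{4n}}+\frac{\mathcal G_n}{\sqrt{4n\gamma_n}},
\qquad \gamma_n:=\log n-2\log\log n-\log 2\pi,
\end{equation}
converges to the Gumbel law. Cipolloni, Erd\H{o}s and Xu~\cite{CEX} proved that $\mathcal G_n$ is tight for general complex i.i.d.\ matrices with all moments finite, building on their work with Schr\"oder on the rightmost eigenvalue~\cite{CESX}. They later established the Gumbel limit as well~\cite{Gumbel}, and Hu and Ma~\cite{HuMa} extracted the rate of convergence from that comparison. The purpose of this paper is to give a short proof of the theorem of~\cite{CEX}. The Gumbel limit comes with it.

\medskip

We now describe how the argument differs from the earlier ones. Both~\cite{CEX} and~\cite{Gumbel} count eigenvalues with a smooth function $f$ supported on a thin annulus, and use Girko's formula to pass to the singular values of $X-z$. This multiplies the errors by $\int|\Delta f|\approx n^{1/2}$. Recovering that factor takes local laws at a cusp, lower tail bounds for the least singular value, cumulant expansions and a decorrelation estimate obtained from Dyson Brownian motion.

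We keep the sharp indicator of the event $\{\rho(X)\le r\}$. As a function of the matrix, this indicator is locally constant unless an eigenvalue lies on the circle $|z|=r$, and in that case the ordinary resolvent $G(z)=(z-X)^{-1}$ has a pole on the circle. Hence a product of the form
\begin{equation}\label{informal}
\Phi(X)=\one\{\rho(X)\le r\}\times\big(\text{a smooth cutoff in the size of $G$ on the circle}\big)
\end{equation}
is a \emph{smooth} function of $X$, and all its derivatives fall on the cutoff. These derivatives consist of entries of $G$, which the cutoff itself controls. We can therefore compare $\E\Phi$ for two ensembles with no a priori information about either of them. Since $\Phi$ lies below the indicator, and the same construction applies to the complementary event, the cutoff has to be removed only for the Ginibre ensemble.

The following power counting, given only for orientation, shows why two matching moments suffice. The third order error in Lindeberg's method is $n^{-3/2}\sum_{a,b}\sup_{|z|=r}|G_{ab}(z)|^3$. For the relevant radii, the off-diagonal entries of the Ginibre resolvent have size about $n^{-1/4}$. The error is thus about $n^{-3/2}\cdot n^2\cdot n^{-3/4}=n^{-1/4}$.

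Several ingredients are borrowed. Lindeberg's method was applied to random matrices by Chatterjee~\cite{Chatterjee}. Building a smooth cutoff for bad configurations into the test function is an idea from the four moment theorem of Tao and Vu~\cite{TV11}. That two matching moments are enough at the non-Hermitian edge was shown, through Hermitization, in~\cite{CES}. The interpolation in Section~\ref{sec:step3} is that of Knowles and Yin~\cite{KY}. Treating a low rank perturbation through the entries of $(z-X)^{-1}$ is standard in the study of outliers~\cite{Tao}. Finally, the recursion along the Schur form in Section~\ref{sec:step1} is a variant of the one used for eigenvector overlaps by Chalker and Mehlig~\cite{CM} and by Bourgade and Dubach~\cite{BD}. Our contribution is the observable~\eqref{informal}, with a norm on $G$ for which the comparison closes.

\subsection*{Notations and conventions}
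We write $f\lesssim g$ or $f=O(g)$ if $|f|\le Cg$. The constants $c,C>0$ depend only on $p$ and $A$ from Assumption~\ref{ass}, and $n$ is large depending on the same two parameters. We denote by $\|\cdot\|_{\HS}$ the Hilbert--Schmidt norm, by $\bs e_a$ the coordinate vectors, and we set $E_{ij}:=\bs e_i\bs e_j^*$. Lebesgue measure on $\C$ is $\dd^2w$. The letter $Y$ stands for a generic matrix in $\C^{n\times n}$. The letter $W=(w_{ab})$ is reserved for a complex Ginibre matrix, whose entries are independent with density $\frac n\pi e^{-n|w|^2}$. Its eigenvalues are $\sigma_1,\dots,\sigma_n$.

\section{Statement of the main result}

\begin{assumption}\label{ass}
The entries $x_{ab}$ of the $n\times n$ matrix $X$ are independent complex random variables, and for some constants $p\in(8/3,3]$ and $A<\infty$ they satisfy
\[
\E x_{ab}=\E x_{ab}^2=0,\qquad \E|x_{ab}|^2=\frac1n,\qquad \E|\sqrt n\,x_{ab}|^p\le A.
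\]
\end{assumption}

\begin{theorem}\label{main}
Let $X$ satisfy Assumption~\ref{ass}. There is a $\tau>0$, depending only on $p$, such that
\begin{equation}\label{kolmogorov}
\sup_{r\ge0}\big|\P(\rho(X)\le r)-\P(\rho(W)\le r)\big|\lesssim n^{-\tau},
\end{equation}
and such that for every positive sequence $C_n$
\begin{equation}\label{tight}
\P\Big(\Big|\rho(X)-1-\sqrt{\frac{\gamma_n}{4n}}\Big|\ge\frac{C_n}{\sqrt{n\log n}}\Big)\lesssim e^{-C_n}+n^{-\tau}.
\end{equation}
In particular, this probability tends to zero whenever $C_n\to\infty$. Moreover, the variable $\mathcal G_n$ in~\eqref{Gn} satisfies $\P(\mathcal G_n\le x)\to\exp(-e^{-x})$ for every $x\in\R$.
\end{theorem}

\begin{remark}
The hypotheses of~\cite[Theorem 2.2]{CEX} imply Assumption~\ref{ass} with $p=3$. Thus~\eqref{tight} contains that theorem, together with the effective bound noted there. We do not need a density or identically distributed entries. Like that theorem, ours concerns the complex case only. We make no claim that the exponent $8/3$ is optimal.
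\end{remark}

\section{Summary of the methods of the proof}

\subsection{Facts about the Ginibre ensemble}
We use three classical results of random matrix theory and no others. They are due to Ginibre~\cite{Ginibre} and Kostlan~\cite{Kostlan}, with the Schur form going back to Dyson; see~\cite[Sections 4.3, 4.7, 6.3 and 6.4]{HKPV}.
\begin{itemize}
\item[(G1)] The eigenvalues of $W$ form a determinantal process. Its kernel is Hermitian and nonnegative definite, with diagonal
\[
\nu(w)=\frac n\pi\,e^{-n|w|^2}\sum_{k=0}^{n-1}\frac{(n|w|^2)^k}{k!}.
\]
\item[(G2)] The set $\{n|\sigma_k|^2\}_{k=1}^n$ has the law of $\{\Gamma_k\}_{k=1}^n$, where the $\Gamma_k$ are independent Gamma variables of shape $k$ and scale one.
\item[(G3)] The matrix $W$ has the law of $UTU^*$, where $U$ is Haar unitary and $T$ is upper triangular with diagonal $(\sigma_1,\dots,\sigma_n)$. The entries of $T$ above the diagonal are i.i.d.\ copies of $w_{11}$. These entries, the diagonal and $U$ are independent.
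\end{itemize}

Set $I(t):=t-1-\log t$. A Poisson variable of mean $nt\ge n$ is at most $n$ with probability at most $e^{-nI(t)}$, by Chernoff's bound. Therefore
\begin{equation}\label{nu}
\int_\C\nu\,\dd^2w=n,\qquad \nu\le\frac n\pi,\qquad \nu(w)\le\frac n\pi e^{-nI(|w|^2)}\quad\text{for }|w|\ge1.
\end{equation}
By (G1) and Hadamard's inequality, the $k$-point correlation function is at most $\nu(w_1)\cdots\nu(w_k)$. Expanding the product, we obtain for every measurable $h\ge0$
\begin{equation}\label{hadamard}
\E\prod_{k=1}^n\big(1+h(\sigma_k)\big)\le\exp\Big(\int_\C h\nu\,\dd^2w\Big).
\end{equation}
We parametrize the radii by
\begin{equation}\label{rv}
r_v:=1+\frac{v}{2\sqrt n},\qquad\text{so that}\qquad nI(r_v^2)=\frac{v^2}2+o(1)\quad\text{uniformly for }0\le v\le\log n.
\end{equation}
The next lemma is Rider's computation~\cite{Rider} in a uniform form. Appendix~\ref{app} recalls its proof.

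\begin{lemma}\label{lem:rider}
Uniformly for $\frac13\sqrt{\log n}\le v\le2\sqrt{\log n}$ we have
\[
-\log\P(\rho(W)\le r_v)=(1+o(1))\sqrt{\frac n{2\pi}}\,\frac{e^{-v^2/2}}{v^2}.
\]
\end{lemma}

\subsection{Proof strategy}
Let $q$ be the smallest even positive integer with $7/q\le 3p/4-2$, and set
\begin{equation}\label{parameters}
\delta:=\frac1{4q},\qquad K:=n^{5/12+2/q}.
\end{equation}
We have $q\ge28$, with equality for $p=3$, and so $K\le n^{41/84}=o(\sqrt n)$. Fix a radius in the window
\begin{equation}\label{window}
r=r_v,\qquad v_-\le v\le v_+,\qquad v_\pm:=\sqrt{(1\pm\delta)\log n}.
\end{equation}
All estimates will be uniform in this window.

We measure the resolvent $G(z)=(z-Y)^{-1}$ on the set $\mathcal Z:=\{re^{2\pi\ii k/n}:1\le k\le n\}$ by
\begin{equation}\label{defN}
M_{ab}=M_{ab}(Y):=\Big(n^{-q}+\sum_{z\in\mathcal Z}|G_{ab}(z)|^q\Big)^{1/q},
\qquad N(Y):=\Big(\sum_{a,b}M_{ab}^3\Big)^{1/3},
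\end{equation}
with $N(Y):=\infty$ if $Y$ has an eigenvalue in $\mathcal Z$. Thus $M_{ab}$ is a smooth substitute for the maximum of $|G_{ab}|$ on the circle. The term $n^{-q}$ only keeps it positive. Fix a smooth function $\omega:[0,\infty)\to[0,1]$ that equals one on $[0,1/8]$ and zero on $[1,\infty)$, and put $\omega(\infty):=0$. Let $\A$ be either of the sets $\{Y:\rho(Y)\le r\}$ and $\{Y:\rho(Y)>r\}$, and define
\begin{equation}\label{defPhi}
\Phi(Y):=\one_\A(Y)\,\omega\big(N(Y)^3/K^3\big).
\end{equation}

The proof has three steps, carried out in Sections~\ref{sec:step1}--\ref{sec:step3}.
\begin{itemize}
\item[Step 1.] For the Ginibre ensemble the cutoff equals one with high probability (Proposition~\ref{prop:ginibre}):
\begin{equation}\label{step1}
\P\big(N(W)>K/2\big)\lesssim n^{-\delta}.
\end{equation}
\item[Step 2.] The function $\Phi$ is smooth, and we bound its second order Taylor remainder in each matrix entry (Lemma~\ref{lem:taylor}). This step is deterministic.
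\item[Step 3.] Summing these remainders gives a one-sided comparison (Proposition~\ref{prop:comparison}):
\begin{equation}\label{step3}
\E\Phi(X)\ge\E\Phi(W)-Cn^{-1/q}.
\end{equation}
\end{itemize}

\begin{proof}[Proof of Theorem~\ref{main}]
By~\eqref{defPhi}, \eqref{step3} and~\eqref{step1},
\[
\P(X\in\A)\ge\E\Phi(X)\ge\E\Phi(W)-Cn^{-1/q}\ge\P(W\in\A)-Cn^{-\delta}.
\]
The two choices of $\A$ are complementary, so $|\P(\rho(X)\le r)-\P(\rho(W)\le r)|\lesssim n^{-\delta}$ in the window~\eqref{window}. By Lemma~\ref{lem:rider}, both $\P(\rho(W)\le r_{v_-})$ and $\P(\rho(W)>r_{v_+})$ are $O(n^{-\delta/2})$, and hence the same holds for $X$. By monotonicity of distribution functions, \eqref{kolmogorov} follows with $\tau=\delta/2$.

Next, $\mathcal G_n\le x$ means that $\rho(X)\le r_v$ with $v=\sqrt{\gamma_n}+x/\sqrt{\gamma_n}$. Since $\sqrt{n/2\pi}\,e^{-\gamma_n/2}=\log n=(1+o(1))\gamma_n$, Lemma~\ref{lem:rider} and~\eqref{kolmogorov} give, uniformly for $|x|\le\gamma_n/2$,
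\[
\P(\mathcal G_n\le x)=\exp\Big(-(1+o(1))\frac{e^{-x-x^2/(2\gamma_n)}}{(1+x/\gamma_n)^2}\Big)+O(n^{-\tau}).
\]
For fixed $x$ this is the Gumbel limit. For $0\le x\le\gamma_n/2$ it yields
\[
\P(|\mathcal G_n|>x)\lesssim e^{-x}+\exp\big(-\tfrac12e^{3x/4}\big)+n^{-\tau}\lesssim e^{-x}+n^{-\tau}.
\]
The last bound extends to $x>\gamma_n/2$ by monotonicity, because $e^{-\gamma_n/2}\lesssim n^{-\tau}$. On the event in~\eqref{tight} we have $|\mathcal G_n|\ge2C_n\sqrt{\gamma_n/\log n}>C_n$, which proves~\eqref{tight}.
\end{proof}

\section{Step 1. Ginibre ensemble: The resolvent on the circle}\label{sec:step1}

\begin{proposition}\label{prop:ginibre}
For $r$ in the window~\eqref{window} we have $\P(N(W)>K/2)\lesssim n^{-\delta}$.
\end{proposition}

In this section $G(z)=(z-W)^{-1}$, and we realize $W=UTU^*$ as in (G3). Set $s:=r-n^{-1/2}=r_{v-2}$. Since $(v-2)^2\ge(1-\delta-o(1))\log n$, it follows from~\eqref{nu} and~\eqref{rv} that
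\begin{equation}\label{sparse}
\nu(w)\le n^{1/2+\delta}\qquad\text{for }|w|\ge s.
\end{equation}
Let $\eta:=n^{-1/2-2\delta}$, and let $\Omega$ be the event that the annulus $\big||w|-r\big|<\eta$ contains no eigenvalue. Integrating~\eqref{sparse} over this annulus gives
\begin{equation}\label{gap}
\P(\Omega^c)\lesssim n^{1/2+\delta}\eta=n^{-\delta}.
\end{equation}

\begin{lemma}\label{lem:HS}
For $|z|=r$ we have $\E\big[\one_\Omega\|G(z)\|_{\HS}^q\big]\lesssim n^{3q/4}$.
\end{lemma}

\begin{proof}
Put $m:=q/2$ and
\[
\varphi(w):=\frac{\one\{|z-w|\ge\eta\}}{n|z-w|^2}\le n^{4\delta}.
\]
Condition on the diagonal of $T$ and assume that $\Omega$ holds. Let $T_k$ be the upper left $k\times k$ block of $T$, and let $\bs t_k\in\C^{k-1}$ be the part of its last column above the diagonal. Set $R_k:=(z-T_k)^{-1}$ and $S_k:=n+\|R_k\|_{\HS}^2$, with $S_0:=n$. From
\[
R_k=\begin{pmatrix}R_{k-1}&(z-\sigma_k)^{-1}R_{k-1}\bs t_k\\0&(z-\sigma_k)^{-1}\end{pmatrix}
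\]
we obtain
\[
S_k=S_{k-1}\big(1+\varphi(\sigma_k)\xi_k\big),\qquad
\xi_k:=\frac{n+n\|R_{k-1}\bs t_k\|^2}{n+\|R_{k-1}\|_{\HS}^2}.
\]
Condition also on $T_{k-1}$. Then $n\|R_{k-1}\bs t_k\|^2$ is a sum of standard exponential variables, weighted by the squared singular values of $R_{k-1}$. So $\xi_k$ is a convex combination of such variables and the constant $1$. By Jensen's inequality its conditional $j$-th moment is at most $j!$. The conditional expectation of $(S_k/S_{k-1})^m$ is therefore at most $1+h(\sigma_k)$, where
\[
h:=\sum_{j=1}^m\binom mj j!\,\varphi^j=m\varphi+O\Big(\sum_{j=2}^m\varphi^j\Big).
\]
Integrating out $\bs t_n,\bs t_{n-1},\dots$ in turn and then using~\eqref{hadamard}, we find
\begin{equation}\label{product}
\E\big[\one_\Omega\|G(z)\|_{\HS}^{q}\big]\le\E[\one_\Omega S_n^m]\le n^m\exp\Big(\int_\C h\nu\,\dd^2w\Big).
\end{equation}

It remains to estimate $\int\varphi^j\nu$ for $1\le j\le m$. On the disk $|w|\le s$ we use $\nu\le n/\pi$. The average of $|z-w|^{-2}$ over the argument of $w$ is $(r^2-|w|^2)^{-1}$, so
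\[
\int_{|w|\le s}\varphi\nu\,\dd^2w\le\log\frac{r^2}{r^2-s^2}\le\frac12\log n+1.
\]
On this disk $|z-w|\ge n^{-1/2}$ and $\varphi\le1$. Hence for $j\ge2$
\[
\int_{|w|\le s}\varphi^j\nu\,\dd^2w\le\frac1{\pi n}\int_{|z-w|\ge n^{-1/2}}\frac{\dd^2w}{|z-w|^4}=1.
\]
Outside the disk, the points with $|z-w|\ge1$ contribute at most $n^{-1}\int\nu=1$. For the remaining points we use~\eqref{sparse} and $\varphi^j\le n^{4\delta(m-1)}\varphi=n^{1/2-4\delta}\varphi$. Thus for $1\le j\le m$
\[
\int_{|w|>s}\varphi^j\nu\,\dd^2w\le1+n^{-3\delta}\int_{\eta\le|z-w|\le1}\frac{\dd^2w}{|z-w|^2}\lesssim1.
\]
Altogether $\int h\nu\le\frac m2\log n+C$, and the right side of~\eqref{product} is $O(n^{3m/2})$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:ginibre}]
Fix $z\in\mathcal Z$ and write $G=G(z)=URU^*$ with $R=(z-T)^{-1}$. If $\bs u$ is uniform on the unit sphere of $\C^d$, then $\E|\bs y^*\bs u|^q\lesssim d^{-q/2}\|\bs y\|^q$ for any fixed $\bs y$.

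Let $\bs x,\bs x'$ be deterministic orthonormal vectors. Then $\bs u=U^*\bs x$ is uniform on the unit sphere and, given $\bs u$, the vector $\bs u'=U^*\bs x'$ is uniform on the unit sphere of $\bs u^\perp$. Taking the expectation over $U$ only, we get
\[
\E_U|\bs u^*R\bs u'|^q\lesssim n^{-q/2}\,\E_U\|R^*\bs u\|^q\lesssim n^{-q}\|R\|_{\HS}^q.
\]
In the last step we applied Minkowski's inequality in $L^{q/2}$ to $\|R^*\bs u\|^2=\sum_a|(R\bs e_a)^*\bs u|^2$. By Lemma~\ref{lem:HS},
\begin{equation}\label{offdiag}
\E\big[\one_\Omega|\bs x^*G\bs x'|^q\big]\lesssim n^{-q/4}.
\end{equation}
This covers the off-diagonal entries of $G$.

For $a\ne b$ we have $G_{aa}-G_{bb}=(\bs e_a+\bs e_b)^*G(\bs e_a-\bs e_b)+G_{ab}-G_{ba}$. So $G_{aa}-G_{bb}$ obeys the bound~\eqref{offdiag}, and after averaging over $b$ so does $G_{aa}-n^{-1}\Tr G$. To control the trace, put $g(w):=\min\{1,(n|z-w|)^{-1}\}$. On $\Omega$ we have $n^{-1}|\Tr G|\le\sum_kg(\sigma_k)$. Splitting the integral at $|z-w|=1$ and using~\eqref{nu} gives $\int g\nu\le3$. Since $e^{g/2}\le1+g$, it follows from~\eqref{hadamard} that $\E[\one_\Omega\exp(|\Tr G|/2n)]\le e^3$. Consequently
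\begin{equation}\label{diag}
\E\big[\one_\Omega|G_{aa}|^q\big]\lesssim1.
\end{equation}

We sum~\eqref{offdiag} and~\eqref{diag} over the $n$ points of $\mathcal Z$ and use Jensen's inequality:
\[
\E\big[\one_\Omega N(W)^3\big]\le\sum_{a,b}\big(\E[\one_\Omega M_{ab}^q]\big)^{3/q}
\lesssim n^{3/q}\big(n^2\cdot n^{-3/4}+n\big)\lesssim n^{-3/q}K^3.
\]
Markov's inequality and~\eqref{gap} complete the proof.
\end{proof}

\section{Step 2. Deterministic estimates: Changing one entry}\label{sec:step2}

We first check that $\Phi$ is smooth on $\C^{n\times n}$, viewed as a real vector space. Since $q$ is even and $M_{ab}>0$, the function $N$ is smooth where it is finite. By H\"older's inequality, for $z\in\mathcal Z$,
\begin{equation}\label{distance}
\frac1{\dist(z,\Spec Y)}\le\|G(z)\|_{\HS}\le n^{1/3}N(Y).
\end{equation}
In particular $N$ is continuous as a map into $(0,\infty]$. If $N(Y)>K$, then $\Phi$ vanishes near $Y$. If $N(Y)\le K$, then by~\eqref{distance} all eigenvalues are at distance at least $n^{-5/6}$ from $\mathcal Z$. Every point of the circle $|z|=r$ is within $2\pi/n$ of $\mathcal Z$, so no eigenvalue lies on the circle, and $\one_\A$ is constant near $Y$. In both cases $\Phi$ is smooth near $Y$.

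For $N(Y)<\infty$ we measure the sensitivity of the cutoff to the entry $(i,j)$ by
\[
\kappa_{ij}(Y):=M_{ji}+\frac{D_{ij}}K,\qquad D_{ij}:=\Big(\sum_{a,b}M_{ai}^3M_{jb}^3\Big)^{1/3}.
\]
Note that $\sum_{i,j}D_{ij}^3=N(Y)^6$. By Minkowski's inequality,
\begin{equation}\label{sumkappa}
\Big(\sum_{i,j}\kappa_{ij}(Y)^3\Big)^{1/3}\le N(Y)+\frac{N(Y)^2}K\le12K\qquad\text{if }N(Y)\le3K.
\end{equation}

\begin{lemma}\label{lem:stability}
Let $t\in\C$ and $Y'=Y+tE_{ij}$.
\begin{itemize}
\item[(a)] If $N(Y)<\infty$ and $|t|\kappa_{ij}(Y)\le1/2$, then $N(Y')\le N(Y)+K$ and $\kappa_{ij}(Y')\le4\kappa_{ij}(Y)$.
\item[(b)] If $N(Y)\le2K$ and $|t|\le t_0:=(24K)^{-1}$, then $N(Y')\le N(Y)+K$ and $\kappa_{ij}(Y)\le4\kappa_{ij}(Y')$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Primes denote quantities associated with $Y'$. On $\mathcal Z$ we have $|tG_{ji}|\le|t|M_{ji}\le1/2$. Hence $z-Y'$ is invertible, and the Sherman--Morrison formula gives
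\begin{equation}\label{SM}
G'_{ab}=G_{ab}+\frac{t\,G_{ai}G_{jb}}{1-tG_{ji}}.
\end{equation}
The triangle inequality in $\ell^q$ and the bound $\|fg\|_{\ell^q}\le\|f\|_{\ell^q}\|g\|_{\ell^q}$ yield
\[
M'_{ab}\le M_{ab}+2|t|M_{ai}M_{jb}.
\]
Taking the $\ell^3$ norm in $(a,b)$, we get $N(Y')\le N(Y)+2|t|D_{ij}\le N(Y)+K$. Taking $b=i$ or $a=j$, we get $M'_{ai}\le2M_{ai}$ and $M'_{jb}\le2M_{jb}$. Thus $\kappa_{ij}(Y')\le4\kappa_{ij}(Y)$.

(b) By~\eqref{sumkappa} we have $|t|\kappa_{ij}(Y)\le1/2$, so (a) gives $N(Y')\le N(Y)+K\le3K$. By~\eqref{sumkappa} again, $|t|\kappa_{ij}(Y')\le1/2$. Now apply (a) to $Y'$ and $-t$.
\end{proof}

\begin{lemma}\label{lem:taylor}
Assume that $N(Y)<\infty$. Let $P(t)$ be the second order Taylor polynomial at $t=0$ of the function $t\mapsto\Phi(Y+tE_{ij})$, in the variables $t$ and $\bar t$. Then
\[
\big|\Phi(Y+tE_{ij})-P(t)\big|\lesssim|t|^p\kappa_{ij}(Y)^p\qquad\text{for all }t\in\C.
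\]
\end{lemma}

\begin{proof}
Fix $\zeta\in\C$ with $|\zeta|=1$, and let $\partial$ be the real directional derivative along $\zeta E_{ij}$. We claim that at every matrix $Y$ with $N(Y)<\infty$,
\begin{equation}\label{derivatives}
|\partial^k\Phi(Y)|\lesssim\kappa_{ij}(Y)^k,\qquad k=1,2,3.
\end{equation}
We may assume that $N=N(Y)\le K$, since otherwise the left side is zero. By~\eqref{SM} we have $\partial^kG_{ab}=k!\,\zeta^kG_{ai}G_{ji}^{k-1}G_{jb}$, and therefore
\[
\|\partial^kG_{ab}\|_{\ell^q(\mathcal Z)}\le k!\,M_{ab}\beta_{ab}^k,\qquad
\beta_{ab}:=M_{ji}+\frac{M_{ai}M_{jb}}{M_{ab}}.
\]
Apply the Leibniz rule to $M_{ab}^q=n^{-q}+\sum_{z}(G_{ab}\overline{G_{ab}})^{q/2}$, and then H\"older's inequality to the $q$ factors in each term. This gives $|\partial^k(M_{ab}^q)|\lesssim M_{ab}^q\beta_{ab}^k$. By the chain rule, $|\partial^k(M_{ab}^3)|\lesssim M_{ab}^3\beta_{ab}^k$. Summing with the inequalities of H\"older and Minkowski, we obtain
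\[
|\partial^k(N^3)|\lesssim\sum_{a,b}M_{ab}^{3-k}\big(M_{ji}M_{ab}+M_{ai}M_{jb}\big)^k
\le N^{3-k}\big(M_{ji}N+D_{ij}\big)^k\le K^3\kappa_{ij}(Y)^k.
\]
As $\one_\A$ is constant near $Y$, one more application of the chain rule proves~\eqref{derivatives}.

Now set $u:=|t|\kappa_{ij}(Y)$. If $u\le1/2$, then $\kappa_{ij}\le4\kappa_{ij}(Y)$ on the segment from $Y$ to $Y+tE_{ij}$, by Lemma~\ref{lem:stability}(a). Taylor's theorem and~\eqref{derivatives} then bound the remainder by $Cu^3$. If $u>1/2$, then $0\le\Phi\le1$ and~\eqref{derivatives} bound it by $C(1+u+u^2)\lesssim u^2$. Since $2\le p\le3$, the remainder is $O(u^p)$ in both cases.
\end{proof}

\section{Step 3. General ensemble: Lindeberg replacement}\label{sec:step3}

\begin{proposition}\label{prop:comparison}
Under Assumption~\ref{ass} we have $\E\Phi(X)\ge\E\Phi(W)-Cn^{-1/q}$.
\end{proposition}

\begin{proof}
Take $X$ and $W$ independent. For $\theta\in[0,1]$, let $X^\theta$ be the matrix whose $(i,j)$ entry is $x_{ij}$ with probability $\theta$ and $w_{ij}$ otherwise. These choices are independent of each other and of $X$ and $W$. Let $Y^{ij}$ be $X^\theta$ with its $(i,j)$ entry set to zero. Then $\E\Phi(X^\theta)$ is a polynomial in $\theta$, and
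\begin{equation}\label{interpolation}
\frac{\dd}{\dd\theta}\E\Phi(X^\theta)=\sum_{i,j}\E\,\Delta_{ij}(Y^{ij}),
\end{equation}
where for a deterministic matrix $Y$ we write
\[
\Delta_{ij}(Y):=\E\Phi(Y+x_{ij}E_{ij})-\E\Phi(Y+w_{ij}E_{ij}).
\]

Suppose first that $N(Y)\le2K$. The variables $x_{ij}$ and $w_{ij}$ have the same mixed moments up to order two, so $\E P(x_{ij})=\E P(w_{ij})$ in Lemma~\ref{lem:taylor}. Hence $|\Delta_{ij}(Y)|\lesssim n^{-p/2}\kappa_{ij}(Y)^p$.

Suppose next that $N(Y)>2K$, possibly with $N(Y)=\infty$. Then $\Phi(Y+tE_{ij})=0$ for all $|t|\le t_0$. Indeed, otherwise $N(Y+tE_{ij})\le K$, and Lemma~\ref{lem:stability}(b) applied to this matrix and $-t$ would give $N(Y)\le2K$. Since $0\le\Phi\le1$, it follows that $\Delta_{ij}(Y)\ge-\P(|w_{ij}|>t_0)=-e^{-nt_0^2}$.

Inserting the two bounds into~\eqref{interpolation}, we obtain
\begin{equation}\label{lower}
\frac{\dd}{\dd\theta}\E\Phi(X^\theta)\ge-Cn^{-p/2}\sum_{i,j}\E\big[\kappa_{ij}(Y^{ij})^p\,;\,N(Y^{ij})\le2K\big]-n^2e^{-nt_0^2}.
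\end{equation}
To use~\eqref{sumkappa} we need all terms to be evaluated at the same matrix, so we put the missing entry back. The entry $X^\theta_{ij}$ is independent of $Y^{ij}$, and Chebyshev's inequality gives $\P(|X^\theta_{ij}|>t_0)\le(24K)^2/n\le1/2$. By Lemma~\ref{lem:stability}(b),
\begin{align*}
\E\big[\kappa_{ij}(Y^{ij})^p\,;\,N(Y^{ij})\le2K\big]
&\le2\,\E\big[\kappa_{ij}(Y^{ij})^p\,;\,N(Y^{ij})\le2K,\ |X^\theta_{ij}|\le t_0\big]\\
&\le2\cdot4^p\,\E\big[\kappa_{ij}(X^\theta)^p\,;\,N(X^\theta)\le3K\big].
\end{align*}
On the last event, H\"older's inequality and~\eqref{sumkappa} give $\sum_{i,j}\kappa_{ij}(X^\theta)^p\le n^{2-2p/3}(12K)^p$. By~\eqref{parameters} and the choice of $q$,
\[
n^{-p/2}\,n^{2-2p/3}K^p=n^{2-3p/4+2p/q}\le n^{-1/q}.
\]
Also $nt_0^2\ge cn^{1/42}$. The right side of~\eqref{lower} is therefore at least $-Cn^{-1/q}$. We conclude by integrating over $\theta\in[0,1]$.
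\end{proof}

\appendix

\section{Proof of Lemma~\ref{lem:rider}}\label{app}

Let $t:=r_v^2$, so that $t-1=(1+o(1))v/\sqrt n$, and let $\Pi$ be a Poisson variable of mean $nt$. By (G2),
\[
\P(\rho(W)\le r_v)=\prod_{k=1}^n(1-\pi_k),\qquad \pi_k:=\P(\Gamma_k>nt)=\P(\Pi<k)\le e^{-nI(t)}=o(1).
\]
Hence $-\log\P(\rho(W)\le r_v)=(1+o(1))\sum_k\pi_k$. Moreover,
\[
\sum_{k=1}^n\pi_k=\sum_{j=1}^nj\,\P(\Pi=n-j)=\P(\Pi=n)\sum_{j\ge1}j\,t^{-j}\prod_{i=0}^{j-1}\Big(1-\frac in\Big).
\]
For every $j\ge1$ the product lies between $1-j^2/n$ and $1$. Since $\sum_jjt^{-j}=t(t-1)^{-2}$ and $\sum_jj^3t^{-j}\lesssim(t-1)^{-4}$, the last sum over $j$ equals
\[
\frac{t}{(t-1)^2}+O\Big(\frac1{n(t-1)^4}\Big)=(1+o(1))\frac n{v^2}.
\]
Finally, Stirling's formula and~\eqref{rv} give
\[
\P(\Pi=n)=(1+o(1))\frac{e^{-nI(t)}}{\sqrt{2\pi n}}=(1+o(1))\frac{e^{-v^2/2}}{\sqrt{2\pi n}}.
\]
Multiplying the last two displays proves the lemma. \qed

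\end{document}
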